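# Chebyshev sets and Klee sets in infinite dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every infinite-dimensional reflexive strictly convex Banach space contains a nonconvex Chebyshev set. This completes the classification of the Banach spaces whose Chebyshev sets are exactly the nonempty closed convex sets. The same construction shows that the theorems of Bauschke, Wang, Ye and Yuan on Bregman nearest and farthest points characterize finite dimension. In the positive direction, we prove that every Chebyshev set in a uniformly convex and uniformly smooth space is an absolute retract, and that every Chebyshev set in a separable Hilbert space is homeomorphic to its closed convex hull.

## 1. Introduction

All spaces are real. We write $B_X$ and $S_X$ for the closed unit ball and the unit sphere of a Banach space $X$, and $B(x,r)$ for an open ball.

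A nonempty closed set $A\subset X$ is a *set of uniqueness* if every point of $X$ has at most one nearest point in $A$. It is *Chebyshev* if every point has exactly one. A nonempty bounded set is a *Klee set* if every point of $X$ has exactly one farthest point in it. For a differentiable convex function $f$, we define *$D_f$-Chebyshev* and *$D_f$-Klee* sets in the same way, replacing $\|a-x\|$ by the Bregman distance
$$D_f(a,x)=f(a)-f(x)-\langle \nabla f(x),a-x\rangle .$$

### Previous results

In Euclidean space, Chebyshev sets are convex (Bunt, Motzkin) and Klee sets are singletons [Kl]. In a finite-dimensional normed space, the Chebyshev sets are exactly the nonempty closed convex sets if and only if the norm is smooth and strictly convex; see [ES, BV]. Bauschke, Wang, Ye and Yuan [BWYY1, BWYY2] extended both Euclidean theorems to Bregman distances of supercoercive Legendre functions on $\mathbb R^n$. Later finite-dimensional refinements are surveyed in [BMW].

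Efimov, Stechkin and Klee asked what happens in infinite dimensions. Johnson [Jo], with a correction by Jiang [Ji], found a nonconvex Chebyshev set in an incomplete inner product space. In December 2026, Bardamov and Skvortsov [BS] constructed one in every infinite-dimensional Hilbert space. By Ficken's inversion [Kl, As], their example also gives a Klee set in Hilbert space that is not a singleton.

Two questions remain. Is there any infinite-dimensional space in which the classical characterization holds? And what does a Chebyshev set look like, if it need not be convex? On the second question, Vlasov [Vl] proved that a Chebyshev set in a uniformly convex space meets each open ball in a connected set; see [AT, BV] for extensions. I know of no earlier result giving even simple connectedness without further hypotheses on the set.

### New results

**Theorem A.** *Every infinite-dimensional reflexive strictly convex Banach space contains a nonconvex Chebyshev set. Consequently, the Chebyshev sets of a Banach space $X$ are exactly its nonempty closed convex sets if and only if $X$ is finite-dimensional, smooth and strictly convex.*

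In particular, $\ell_p$ and $L_p[0,1]$ contain nonconvex Chebyshev sets for all $1<p<\infty$.

**Theorem B.** *Let $X$ be reflexive. Let $f:X\to\mathbb R$ be continuous, Gâteaux differentiable, strictly convex and supercoercive, meaning $f(x)/\|x\|\to\infty$ as $\|x\|\to\infty$. The following are equivalent:*

1. *$X$ is finite-dimensional;*
2. *every closed bounded $D_f$-Klee set is a singleton;*
3. *every closed $D_f$-Chebyshev set is convex.*

**Theorem C.**

1. *Let $X$ be separable, infinite-dimensional and strictly convex, with modulus of smoothness $O(\tau^2)$; for example, $X=L_p[0,1]$ with $2\le p<\infty$. For every $\varepsilon\in(0,1)$ there is a closed convex Klee set $C$ with $(1-\varepsilon)B_X\subset C\subset B_X$.*
2. *In $\ell_2$, the distance function of every nonempty set is a pointwise limit of distance functions of Chebyshev sets. The farthest-distance function of every nonempty bounded set is a pointwise limit of farthest-distance functions of Klee sets.*

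Despite this abundance of examples, Chebyshev sets have the topology of convex sets.

**Theorem D.** *Let $A$ be a set of uniqueness in a uniformly convex and uniformly smooth Banach space $X$.*

1. *For every continuous $\eta:X\setminus A\to(0,\infty)$ there is a continuous retraction $R:X\to A$ with $\|x-Rx\|\le \operatorname{dist}(x,A)+\eta(x)$ for $x\notin A$. In particular, $A$ is an absolute retract.*
2. *The intersection of $A$ with any open ball is empty or contractible.*

**Theorem E.** *A set of uniqueness in a separable Hilbert space is either convex and boundedly compact, or homeomorphic to $\ell_2$. In particular, every Chebyshev set in a separable Hilbert space is homeomorphic to its closed convex hull.*

### Methods and credit

Section 2 shares its overall plan with [BS]. One builds a convex function that is constant on segments running to the boundary, and a sequence of tests selects the direction of each segment from a rough curve. The construction in [BS] relies on orthogonal summands, Bessel's inequality and quadratic identities. We replace these by stopping times and a localization lemma, which work on an arbitrary convex body. The passage from the convex function to a Chebyshev set in §3.1 adapts [BS, Proposition 2.1].

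Sections 4 and 5 are independent of that construction. Their main tool is a version, for continuous families of points, of Stechkin's theorem [St] that best approximation is generically well posed. Its countable decomposition follows an idea of Preiss and Zajíček [PZ]. The link between continuous near-best selections and higher connectedness of intersections with balls is due to Tsar'kov [Ts]; we prove what we need directly.

## 2. A convex function with prescribed flat segments

**Theorem 2.1.** *Let $E$ be a separable infinite-dimensional reflexive space. Let $\Omega\subset E$ be bounded, closed and convex with nonempty interior, let $\Phi\subset E^*$ be finite, and let $\varepsilon>0$. There are a partition of $\Omega$ into sets, called leaves, and a convex $C^2$ function $G:E\to[0,\infty)$ such that:*

- **(L1)** *each leaf is a single point of $\partial\Omega$, or a segment $[z,z']$ with $z\in\operatorname{int}\Omega$ and $z'\in\partial\Omega$;*
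- **(L2)** *$G$ and all members of $\Phi$ are constant on each leaf;*
- **(L3)** *if $u,u'$ lie in different leaves, then $G$ is not affine on $[u,u']$;*
- **(L4)** *$G$, $\|G'\|$ and $\|G''\|$ are at most $\varepsilon$ on $\Omega$.*

Each leaf thus meets $\partial\Omega$ exactly once.

We may assume $0\in\operatorname{int}\Omega$. The symbols $\operatorname{int}\Omega$ and $\partial\Omega$ always refer to the norm topology. Otherwise, in this section $\Omega$ carries its weak topology, which is compact and metrizable.

### 2.1. Coordinates and a rough curve

Choose a linearly independent sequence in $E^*$ that separates points and begins with a basis of $\operatorname{span}\Phi$. The usual biorthogonalization gives a biorthogonal system $(e_j,e_j^*)$ such that $\|e_j\|=1$, the $e_j^*$ separate points, and $\Phi\subset\operatorname{span}\{e_1^*,\dots,e_N^*\}$ for some $N\ge1$. Put $\pi_k=(e_1^*,\dots,e_k^*):E\to\mathbb R^k$.

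**Lemma 2.2.** *There is a norm-continuous curve $\nu:(0,\infty)\to S_E$ with the following properties for every $T>0$.*

(a) *$e_j^*(\nu(T))=0$ for $j\le T+1$.*

(b) *Suppose $w\in E$ is annihilated by every finite linear combination of the $e_j^*$ that vanishes on $\nu(T')$ for all $T'$ near $T$. Then $w\in\mathbb R\nu(T)$.*

*Proof.* Let $\Lambda(s)=\operatorname{dist}(s,\mathbb Z)$. Choose positive multiples $M_j$ of $(j+1)!$ such that $L_j:=2^{-j}M_j\ge j\|e_j^*\|$. Define
$$\gamma_j(T)=2^{-j}\min\{\Lambda(M_jT+j/4),\,(j-1-T)_+\},\qquad \gamma(T)=\sum_j\gamma_j(T)e_j .$$
The curve $\gamma$ is continuous. Each $\gamma_j$ is piecewise affine with rational break points.

Fix $T$. For $|s|$ small, depending on $j$, write
$$\gamma_j(T+s)=\gamma_j(T)+\alpha_js+\beta_j|s|.$$
If $T$ is irrational, then all $\beta_j$ vanish, and for large $j$ we have $|\alpha_j|=L_j$ and $\gamma_j(T)>0$. If $T$ is rational, then $M_jT\in\mathbb Z$ for large $j$. For large $j\equiv0\pmod 4$ this gives $(\alpha_j,\beta_j)=(0,L_j)$. For large $j\equiv1\pmod4$ it gives $(\alpha_j,\beta_j)=(L_j,0)$ and $\gamma_j(T)>0$.

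In both cases $\gamma(T)\neq0$. Set $\nu=\gamma/\|\gamma\|$. Property (a) is immediate.

Let $w$ be as in (b). Every finitely supported sequence that annihilates $(\gamma_j(T))$, $(\alpha_j)$ and $(\beta_j)$ also annihilates $(e_j^*(w))$. By linear algebra, there are scalars $a,b,c$ with
$$e_j^*(w-a\gamma(T))=b\alpha_j+c\beta_j\qquad\text{for all }j.$$
The left side is $O(\|e_j^*\|)=o(L_j)$. Hence $b=0$, and also $c=0$ if $T$ is rational. In both cases $w=a\gamma(T)$. ∎

### 2.2. Stopping times and leaves

Define the weakly compact convex sets
$$C_n(T)=\tfrac n{n+1}\Omega+[0,\operatorname{diam}\Omega]\,\nu(T).$$

**Lemma 2.3.** *There are continuous functions $T_n:\Omega\to[N,\infty]$, with $T_1\equiv N$ and $T_{n+1}\ge T_n+1$, such that the following hold whenever $T_n(u)=T<\infty$.*

(a) *If $u'\in\Omega$ and $\pi_{\lfloor T\rfloor}u'=\pi_{\lfloor T\rfloor}u$, then $T_n(u')=T$.*

(b) *$T_{n+1}(u)=\infty$ if and only if $u\in C_n(T)$.*

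(c) *If $T_{n+1}(u)=S<\infty$, then $\pi_{\lfloor S\rfloor}u\notin\pi_{\lfloor S\rfloor}C_n(T)$.*

*Proof.* Suppose $T_n$ is continuous and satisfies (a). Where $T_n(u)<\infty$, put
$$d_k(u)=\operatorname{dist}\bigl(\pi_ku,\ \pi_kC_n(T_n(u))\bigr),$$
using the Euclidean distance in $\mathbb R^k$. These functions are continuous and nondecreasing in $k$. By weak compactness, they all vanish at $u$ exactly when $u\in C_n(T_n(u))$.

For real $S$, set
$$I(u,S)=\int_{T_n(u)+1}^{S}d_{\lfloor s\rfloor}(u)\,ds$$
if $T_n(u)+1<S$, and $I(u,S)=0$ otherwise. This is continuous in each variable. As a function of $S$, once it is positive it increases strictly to infinity.

Let $T_{n+1}(u)$ be the solution of $I(u,S)=1$, or $\infty$ if there is none. Then $\{T_{n+1}<S\}=\{I(\cdot,S)>1\}$ and $\{T_{n+1}>S\}=\{I(\cdot,S)<1\}$, so $T_{n+1}$ is continuous. Properties (b) and (c) follow from the definition and the monotonicity of $d_k$.

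Finally, suppose $T_{n+1}(u)=S<\infty$ and $\pi_{\lfloor S\rfloor}u'=\pi_{\lfloor S\rfloor}u$. Then $T_n(u')=T_n(u)$ and $d_k(u')=d_k(u)$ for $k\le S$. Thus $I(u',S)=1$, which proves (a) for $T_{n+1}$. ∎

Say that $u$ has *type $n$* if $T_n(u)<\infty=T_{n+1}(u)$. With $T=T_n(u)$, define its direction and its leaf by
$$v(u)=\nu(T),\qquad L(u)=(u+\mathbb R\nu(T))\cap C_n(T)\cap\Omega .$$
By Lemmas 2.2(a) and 2.3(a,b), we have $u\in L(u)$, and every point of $L(u)$ has the same type, direction and leaf as $u$. The line $u+\mathbb R\nu(T)$ meets $\frac n{n+1}\Omega\subset\operatorname{int}\Omega$. The leaf runs from the first point of this oriented line in $\frac n{n+1}\Omega$ to its last point in $\Omega$.

If all $T_n(u)$ are finite, say that $u$ has *type $\infty$*, and put $v(u)=0$ and $L(u)=\{u\}$. Such a point lies in none of the sets $\frac n{n+1}\Omega$, so it belongs to $\partial\Omega$.

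This proves (L1). Lemma 2.2(a) and the monotonicity of $(T_n)$ also give
$$T_n(u)<\infty\quad\Longrightarrow\quad e_j^*(v(u))=0\ \text{ for } j\le T_n(u)+1. \tag{2.1}$$
In particular, the members of $\Phi$ are constant on leaves.

### 2.3. Convex functions separate the leaves

Let $\mathcal C$ be the class of functions $h\circ\pi_k$, where $k\geq1$ and $h$ is convex and $C^\infty$ on $\mathbb R^k$. Put
$$\mathcal G=\{g\in\mathcal C:\ g'(u)v(u)=0\text{ for all }u\in\Omega\}.$$
This is a convex cone containing the constants, and its members are constant on leaves.

Call $u,u'\in\Omega$ equivalent if $g(u)=g(u')$ for all $g\in\mathcal G$. The equivalence classes are compact; we call them *fibres*.

**Lemma 2.4 (localization).** *Let $F$ be a fibre, let $O\supset F$ be open in $\Omega$, and let $h\in\mathcal C$ satisfy $h'(u)v(u)=0$ for $u\in O$. Then $h$ is constant on $F$.*

*Proof.* Scale $h$ so that $|h|\le1$ on $\Omega$. For each $u\in\Omega\setminus O$, choose $g\in\mathcal G$ whose value $c$ on $F$ differs from $g(u)$. Replacing $g$ by $e^g$, we may assume $g>0$ on $E$. Then
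$$(g-c)^2=(g^2+c^2)-2cg$$
is a difference of members of $\mathcal G$. Since $\Omega\setminus O$ is compact, adding finitely many such functions and scaling gives $g_1,g_2\in\mathcal G$ with
$$g_1-g_2=0\ \text{ on }F,\qquad g_1-g_2\ge6\ \text{ on }\Omega\setminus O .$$

Choose a smooth convex function $\chi$ with $\chi(s)=|s|$ for $|s|\ge1$, and put $\mu(s,t)=\frac12(s+t+\chi(s-t))$. The function $\mu$ is smooth, convex and nondecreasing in each variable. It equals $\max(s,t)$ when $|s-t|\ge1$. Hence
$$\tilde g=\mu(g_1,\ g_2+h+3)\in\mathcal C.$$
On $O$, the chain rule gives $\tilde g'(u)v(u)=0$. Near each point of $\Omega\setminus O$, we have $\tilde g=g_1$. So $\tilde g\in\mathcal G$.

On $F$ we have $\tilde g=g_2+h+3$. Both $\tilde g$ and $g_2$ are constant there, and therefore so is $h$. ∎

**Lemma 2.5.** *Every fibre $F$ is contained in a leaf.*

*Proof.* We first show by induction that each $T_n$ is constant on $F$. This holds for $T_1$. Suppose $T_n\equiv T$ on $F$, and let $S=\min_FT_{n+1}$ be attained at $u_0$. If $S=\infty$, there is nothing to prove. Otherwise $T<\infty$; put $k=\lfloor S\rfloor$.

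By Lemma 2.3(c), there are $\ell\in\operatorname{span}\{e_1^*,\dots,e_k^*\}$ and $c\in\mathbb R$ with
$$\ell(u_0)>c>\max_{C_n(T)}\ell .$$
Choose $\eta>0$ so that $\ell<c$ on $C_n(T')$ whenever $|T'-T|<\eta$. Let $\kappa$ be a smooth convex function that vanishes on $(-\infty,0]$ and is positive elsewhere. Consider
$$h=\kappa(\ell-c),\qquad O=\{|T_n-T|<\eta,\ T_{n+1}>S-1\}\supset F .$$
Let $u\in O$. If $T_{n+1}(u)=\infty$, then $u\in C_n(T_n(u))$, so $h'(u)=0$. If $T_{n+1}(u)<\infty$, then $\ell(v(u))=0$ by (2.1). Lemma 2.4 therefore shows that $h\equiv h(u_0)>0$ on $F$.

It follows that $F$ misses $C_n(T)$. So $F$ lies in the open set $\{S-1<T_{n+1}<\infty\}$, on which $\pi_kv=0$ by (2.1). By Lemma 2.4 again, $\pi_k$ is constant on $F$. Lemma 2.3(a) now gives $T_{n+1}\equiv S$ on $F$, completing the induction.

All points of $F$ thus have the same type. Suppose the type is $\infty$. For each $j$, we have $e_j^*(v)=0$ on the open set $\{T_j<\infty\}\supset F$, because $T_j\ge j$. So every coordinate is constant on $F$, and $F$ is a point.

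Suppose the type is $n$, with $T_n\equiv T$. Let $\ell\in\operatorname{span}\{e_1^*,\dots,e_k^*\}$ vanish on $\nu(T')$ for $|T'-T|<\eta$. By the definition of $v$ and (2.1), we have $\ell(v)=0$ on
$$\{|T_n-T|<\eta,\ T_{n+1}>k\}\supset F .$$
So $\ell$ is constant on $F$. Lemma 2.2(b) gives $F-F\subset\mathbb R\nu(T)$. Since also $F\subset C_n(T)$, the fibre lies in a leaf. ∎

*Proof of Theorem 2.1.* By Lemma 2.5, the open sets $\{(u,u'):g(u)\ne g(u')\}$, with $g\in\mathcal G$, cover the pairs of points in different leaves. Since $\Omega\times\Omega$ is second countable, countably many functions $g_i$ suffice.

Put $G=\sum_i\varepsilon_ie^{g_i}$. Choose $\varepsilon_i>0$ so that the $i$-th term and its first two derivatives are bounded by $2^{-i}\varepsilon$ on $i\Omega$. Then $G$ is convex and $C^2$, and it satisfies (L2) and (L4). If $g_i(u)\ne g_i(u')$, then $e^{g_i}$ satisfies the strict midpoint inequality for $u,u'$. Hence so does $G$, which proves (L3). ∎

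## 3. Proofs of Theorems A, B and C

**Lemma 3.1.** *In Theorem 2.1, let $q:E\to\mathbb R$ be a convex function that depends only on the functionals in $\Phi$, and let $\xi\in E^*$.*

(a) *The minimizers of $G+q+\xi$ on $\Omega$ lie in one leaf, and exactly one of them belongs to $\partial\Omega$.*

(b) *Let $K=\{u\in\Omega:G(u)+q(u)\le0\}$. Suppose that $G+q<0$ somewhere on $\Omega$, and that no minimizer of $\xi$ on $\Omega$ lies in $K$. Then all minimizers of $\xi$ on $K$ satisfy $G+q=0$, and exactly one of them belongs to $\partial\Omega$.*

*Proof.* (a) Minimizers exist by weak compactness. On a segment between two minimizers, the convex functions $G$ and $q+\xi$ have constant sum, so both are affine. By (L3), all minimizers lie in one leaf.

Suppose a minimizer $u$ is an interior point, and let $v$ be the direction of its leaf. Then $G'(u)v=0$, and $q$ is constant on $u+\mathbb Rv$. Minimality gives $\xi(v)=0$. So the whole leaf consists of minimizers, including its boundary point.

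(b) By the Lagrange multiplier theorem under Slater's condition, there is $\lambda\ge0$ with
$$\min_\Omega\bigl(\xi+\lambda(G+q)\bigr)=\min_K\xi .$$
The hypothesis on $\xi$ forces $\lambda>0$. Every minimizer on the right is a minimizer on the left and satisfies $G+q=0$. The minimizers on the left lie in one leaf, on which $G+q$ is constant. Hence the two sets of minimizers coincide, and (a) applies. ∎

### 3.1. Proof of Theorem A

First let $X$ be separable. Apply Theorem 2.1 to $\Omega=B_{X^*}$, and define
$$m(x)=\min_{g\in B_{X^*}}\bigl(1+G(g)-\langle g,x\rangle\bigr),\qquad A=\{m\le0\}.$$
The function $m$ is $1$-Lipschitz, and $1-\|x\|\le m(x)\le1+\varepsilon-\|x\|$. So $A$ is closed, omits $0$, and contains every point of norm at least $1+\varepsilon$. In particular, $A$ is not convex.

Let $m(x)>0$. By Lemma 3.1(a), exactly one $g_0\in S_{X^*}$ attains the minimum defining $m(x)$. By reflexivity and strict convexity, exactly one $j\in S_X$ satisfies $\langle g_0,j\rangle=1$. Testing with $g_0$ shows that $x+m(x)j\in A$. Together with the Lipschitz bound, this gives $\operatorname{dist}(x,A)=m(x)$.

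Let $a$ be any nearest point, and let $g$ attain the minimum defining $m(a)$. Then
$$m(x)\le1+G(g)-\langle g,x\rangle=m(a)+\langle g,a-x\rangle\le\|g\|\,m(x)\le m(x).$$
Equality holds throughout. Thus $g=g_0$ and $a=x+m(x)j$, so $A$ is Chebyshev.

For general $X$, choose a separable infinite-dimensional closed subspace $V\subset X^*$. Let $Q:X\to Y=X/V_\perp$ be the quotient map. Since $Y^*=V$, the space $Y$ is separable, reflexive and infinite-dimensional. Each $y\in Y$ has exactly one preimage of norm $\|y\|$. Lifting two unit vectors in this way shows that $Y$ is strictly convex.

Take a nonconvex Chebyshev set $A\subset Y$. Then $Q^{-1}(A)$ is nonconvex and Chebyshev. Indeed, if $a$ is the point of $A$ nearest to $Qx$, then the only point of $Q^{-1}(A)$ nearest to $x$ is $x+z$, where $z$ is the preimage of $a-Qx$ of least norm.

Finally, the Day–James theorem states that all nonempty closed convex subsets of a Banach space are Chebyshev if and only if the space is reflexive and strictly convex [Me, §5.1]. Combined with the first assertion and the finite-dimensional theorem quoted in the introduction, it gives the classification. ∎

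### 3.2. Proof of Theorem B

**Proposition 3.2.** *Let $X$ be separable, reflexive and infinite-dimensional. Let $f:X\to\mathbb R$ be continuous, strictly convex and supercoercive. Let $p$ be the maximum of finitely many continuous affine functions, and let $\varepsilon>0$.*

(a) *There is a closed set $A$ with $\{f-p\ge\varepsilon\}\subset A\subset\{f-p\ge0\}$ on which $f-x^*$ has exactly one minimizer for every $x^*\in X^*$.*

(b) *If $\inf(f+p)<-\varepsilon$, there is a closed bounded convex set $C$ with $\{f+p\le-\varepsilon\}\subset C\subset\{f+p\le0\}$ on which $f-x^*$ has exactly one maximizer for every $x^*\in X^*$.*

*Proof.* The function $|p|+\varepsilon-f/2$ is bounded above. We can therefore choose $\tau>\inf f$ so large that
$$t\ge f(x),\ \ t\ge\tau\quad\Longrightarrow\quad |p(x)|+\varepsilon<t. \tag{3.1}$$
Apply Theorem 2.1 in $X\times\mathbb R$ to
$$\Omega=\{(x,t):f(x)\le t\le\tau\},$$
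with $\Phi$ consisting of the coordinate $t$ and the linear parts of the functions defining $p$. A point of $\partial\Omega$ with $t<\tau$ lies on the graph of $f$. Given $x^*$, write $\xi(x,t)=t-\langle x^*,x\rangle$.

(a) Take $q(x,t)=p(x)-t$, and let $K$ be as in Lemma 3.1(b). By (3.1), $G+q<0$ on the top face $\Omega\cap\{t=\tau\}$. Define
$$A=\{f\ge\tau\}\cup\{x:(x,f(x))\in K\}.$$
This set is closed. It satisfies the required inclusions by (3.1) and $0\le G\le\varepsilon$ on $\Omega$.

Let $x_0$ be the unique minimizer of $f-x^*$ on $X$. If $x_0\in A$, we are done. Otherwise $(x_0,f(x_0))$ is the unique minimizer of $\xi$ on $\Omega$, and it lies outside $K$. By Lemma 3.1(b), all minimizers of $\xi$ on $K$ have $t<\tau$, and exactly one has the form $(a,f(a))$. So $a$ is the unique minimizer of $f-x^*$ on $A\cap\{f\le\tau\}$.

If $f(x)>\tau$, the segment from $(a,f(a))$ to $(x,f(x))$ crosses the top face at a point of $K$ that is not a minimizer. Hence $\xi(x,f(x))>\xi(a,f(a))$.

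(b) Take $q(x,t)=p(x)+t$, and let $C$ be the projection of the corresponding set $K$ onto $X$. It is convex and weakly compact. The required inclusions and Slater's condition follow from the hypothesis, (3.1) and $0\le G\le\varepsilon$ on $\Omega$.

Every maximizer of $\xi$ on $\Omega$ lies in the top face, which misses $K$ by (3.1). Apply Lemma 3.1(b) to $-\xi$. Exactly one maximizer of $\xi$ on $K$ has the form $(a,f(a))$. For $(x,t)\in K$,
$$f(x)-\langle x^*,x\rangle\le\xi(x,t)\le f(a)-\langle x^*,a\rangle .$$
Equality throughout forces $t=f(x)$, and then $x=a$. ∎

*Proof of Theorem B.* In finite dimensions, (2) and (3) are [BWYY2, Theorem 4.4] and [BWYY1, Theorem 4.7].

Let $X$ be infinite-dimensional, and choose a separable infinite-dimensional closed subspace $Y$. For each $x\in X$, the function $D_f(\cdot,x)$ differs on $Y$ from $f$ by a continuous affine function. Apply Proposition 3.2 to $f|_Y$.

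In (a), take $p$ to be a constant larger than $\inf_Yf$. The resulting $D_f$-Chebyshev set has nonempty bounded complement in $Y$, so it is not convex. In (b), take $p$ to be a sufficiently negative constant. The resulting $D_f$-Klee set has interior points relative to $Y$, so it is not a singleton. ∎

### 3.3. Proof of Theorem C

(1) The space $X$ is reflexive. Its dual is smooth and has modulus of convexity of power type $2$ [LT, §1.e]. For $g_0\in S_{X^*}$, let $j(g_0)$ be the unit vector at which $g_0$ attains its norm. There is then $c>0$ with
$$1-\langle g,j(g_0)\rangle\ \ge\ 2-\|g+g_0\|\ \ge\ c\|g-g_0\|^2\qquad(g,g_0\in S_{X^*}).$$
Decrease $\varepsilon$ so that $(1-2\varepsilon)c\ge\varepsilon/2$. Apply Theorem 2.1 to $B_{X^*}$, and put
$$C=\{a\in X:\ \langle g,a\rangle+G(g)\le1\text{ for all }g\in S_{X^*}\}.$$
Then $(1-\varepsilon)B_X\subset C\subset B_X$.

We claim that for each $g_0\in S_{X^*}$, exactly one $a\in C$ gives equality in the constraint indexed by $g_0$. Put
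$$\lambda=1-G(g_0)+\langle g_0,G'(g_0)\rangle\ge1-2\varepsilon,\qquad a_0=\lambda j(g_0)-G'(g_0).$$
For $g\in S_{X^*}$,
$$1-G(g)-\langle g,a_0\rangle=\lambda\bigl(1-\langle g,j(g_0)\rangle\bigr)-\bigl(G(g)-G(g_0)-\langle g-g_0,G'(g_0)\rangle\bigr).$$
This is at least $(\lambda c-\varepsilon/2)\|g-g_0\|^2\ge0$, and it vanishes at $g=g_0$. So $a_0$ is such a point.

Let $a$ be any such point, and let $h\in X^*$ annihilate $j(g_0)$. Differentiating the constraint along the curve $(g_0+sh)/\|g_0+sh\|=g_0+sh+o(s)$ gives $\langle h,a+G'(g_0)\rangle=0$. Thus $a+G'(g_0)\in\mathbb Rj(g_0)$. Evaluating at $g_0$ gives $a=a_0$, which proves the claim.

Now fix $x\in X$. By Lemma 3.1(a), the function $1-G(g)-\langle g,x\rangle$ has exactly one maximizer $g_0$ on $S_{X^*}$. Let $r$ be the maximum value. If $a\in C$ and $g\in S_{X^*}$ norms $a-x$, then
$$\|a-x\|\le1-G(g)-\langle g,x\rangle\le r.$$
Equality throughout forces $g=g_0$ and $a=a_0$. Conversely, $\|a_0-x\|\ge\langle g_0,a_0-x\rangle=r$. So $a_0$ is the unique farthest point.

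(2) Let $(x_i)$ be dense in $\ell_2$, and take $f=\|\cdot\|^2$ and $\varepsilon=1/n$. Given a nonempty set $F$, put $d_i=\operatorname{dist}(x_i,F)$ and define $p$ by
$$f(x)-p(x)=\varepsilon+\min_{i\le n}\bigl(\|x-x_i\|^2-d_i^2\bigr).$$
Proposition 3.2(a) gives a Chebyshev set $A_n\supset F$ with $\operatorname{dist}(x_i,A_n)^2\ge d_i^2-1/n$ for $i\le n$.

For bounded $F$, put $r_i=\sup_{a\in F}\|a-x_i\|$ and define $p$ by
$$f(x)+p(x)=\max_{i\le n}\bigl(\|x-x_i\|^2-r_i^2\bigr)-2\varepsilon .$$
Proposition 3.2(b) gives a Klee set $C_n\supset F$ with $\sup_{a\in C_n}\|a-x_i\|^2\le r_i^2+2/n$ for $i\le n$.

In both cases the distance functions converge at every $x_i$. They are $1$-Lipschitz, so they converge everywhere. ∎

## 4. Chebyshev sets are absolute retracts

### 4.1. Discs can avoid the singular set

Let $\varphi:X\to\mathbb R$ be any function. Call a bounded sequence $(b_m)$ in $X^*$ a *subgradient sequence at $x$* if, for every $\gamma>0$, there are $r>0$ and numbers $\varepsilon_m\to0$ such that
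$$\varphi(y)\ge\varphi(x)+\langle b_m,y-x\rangle-\gamma\|y-x\|-\varepsilon_m\qquad(\|y-x\|\le r). \tag{4.1}$$
Call $x$ *singular* if some subgradient sequence at $x$ has no norm-convergent subsequence.

Let $\mathbb D$ be the closed unit ball of $\mathbb R^k$. For $k=0$, it is a point with empty boundary.

**Proposition 4.1.** *Let $X^*$ be separable. Every continuous map $\sigma:\mathbb D\to X$ is a uniform limit of continuous maps that agree with $\sigma$ on $\partial\mathbb D$ and take no singular value on $\mathbb D\setminus\partial\mathbb D$.*

*Proof.* **Step 1: decomposition.** Fix positive rationals $\delta,r$ and an element $e$ of a countable dense subset of $X^*$. Put
$$\gamma=\frac{\delta}{30(k+3)} .$$
Let $Z$ be the set of points $x$ at which (4.1) holds, with these $\gamma$ and $r$, for some $\varepsilon_m\to0$ and some bounded sequence satisfying
$$b_m\to b\ \text{ weak}^*,\qquad\|b-e\|\le\gamma,\qquad\|b_m-b\|\ge\delta .$$
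These countably many sets $Z$ cover the singular set.

Let $x,x'\in Z$ with $\|x-x'\|\le r$, and let $b,b'$ be the corresponding limits. Add (4.1) at $x$, with $y=x'$, to the limit of (4.1) at $x'$, with $y=x$. Since $\|b-b'\|\le2\gamma$, we obtain
$$\langle b_m-b,\,x'-x\rangle\le4\gamma\|x'-x\|+\varepsilon_m. \tag{4.2}$$

The continuous maps $\tau:\mathbb D\to X$ that agree with $\sigma$ on $\partial\mathbb D$ form a complete metric space. For compact $L\subset\mathbb D\setminus\partial\mathbb D$, the condition $\tau(L)\cap\overline Z=\emptyset$ defines an open subset of it. By Baire's theorem, it suffices to show that this subset is dense.

**Step 2: the perturbation.** Fix $\tau$. Let $t>0$ be small enough that $\rho=(k+3)t\le r/2$. Cover $L$ by finitely many nonempty open sets $U_i\subset\mathbb D\setminus\partial\mathbb D$ such that $\operatorname{diam}\tau(U_i)\le t$ and no point lies in more than $k+1$ of them. Choose continuous functions $\psi_i:\mathbb D\to[0,1]$, vanishing off $U_i$, with $\max_i\psi_i=1$ on $L$. Pick $y_i\in\tau(U_i)$, and put $Z_i=Z\cap B(y_i,\rho)$.

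We choose $f_i\in X^*$ and $v_i\in B_X$ inductively. If $Z_i=\emptyset$, take both to be zero. Otherwise pick $x_i\in Z_i$, with its data $b_m,b,\varepsilon_m$. For sufficiently large $m$, we have $\varepsilon_m\le\gamma t$, and $f_i=b_m-b$ satisfies
$$|\langle f_i,\tau(s)-x_i\rangle|\le\gamma t\quad(s\in\mathbb D),\qquad|\langle f_i,v_j\rangle|\le\gamma\quad(j<i),$$
$$\operatorname{dist}\bigl(f_i,\operatorname{span}\{f_j:j<i\}\bigr)>\delta/3 .$$
The first two inequalities hold because a bounded weak\*-null sequence tends to zero uniformly on compact sets. If the third failed for infinitely many $m$, a subsequence would satisfy $\limsup\|b_m-b-g\|\le\delta/3$ for some fixed $g$ in the span. Weak\* lower semicontinuity would give $\|g\|\le\delta/3$, contradicting $\|b_m-b\|\ge\delta$.

By the third inequality and the Hahn–Banach theorem, we can choose $v_i\in B_X$ with
$$\langle f_i,v_i\rangle\ge\delta/3,\qquad\langle f_j,v_i\rangle=0\quad(j<i).$$
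Put $\tilde\tau=\tau+t\sum_i\psi_iv_i$. This map agrees with $\tau$ on $\partial\mathbb D$, and $\|\tilde\tau-\tau\|\le(k+1)t$.

**Step 3: avoidance.** Suppose $\tilde\tau(s)\in\overline Z$ for some $s\in L$, and choose $i$ with $\psi_i(s)=1$. Since $\|\tilde\tau(s)-y_i\|\le(k+2)t<\rho$, we have $\tilde\tau(s)\in\overline{Z_i}$. By (4.2),
$$\langle f_i,\tilde\tau(s)-x_i\rangle\le8\gamma\rho+\gamma t=(8k+25)\gamma t .$$
But the construction gives
$$\langle f_i,\tilde\tau(s)-x_i\rangle\ge t\delta/3-(k+1)\gamma t=(9k+29)\gamma t .$$
This contradiction proves density. ∎

### 4.2. Proof of Theorem D

Write $d(x)=\operatorname{dist}(x,A)$. Let $W$ be the set of points $x$ for which every minimizing sequence in $A$ converges. Equivalently,
$$\operatorname{diam}\bigl(A\cap B(x,s)\bigr)\to0\quad\text{as }s\downarrow d(x).$$
Then $A\subset W$. The nearest-point map $P:W\to A$ is continuous, because $x_n\to x$ makes $(Px_n)$ a minimizing sequence for $x$.

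**Lemma 4.2.** *Every continuous map $\sigma:\mathbb D\to X$ is a uniform limit of continuous maps that agree with $\sigma$ on $\partial\mathbb D$ and send $\mathbb D\setminus\partial\mathbb D$ into $W$.*

*Proof.* First let $X$ be separable. By Proposition 4.1, it suffices to show that $x\in W$ whenever $x\notin A$ is not singular for $\varphi=-d$.

Let $(a_m)$ be minimizing for $x$, and let $b_m\in S_{X^*}$ norm $a_m-x$. Since $\|a_m-x\|\ge d(x)>0$, uniform smoothness gives, for each $\gamma>0$, an $r>0$ such that
$$d(y)\le\|a_m-y\|\le\|a_m-x\|-\langle b_m,y-x\rangle+\gamma\|y-x\|\qquad(\|y-x\|\le r).$$
Thus $(b_m)$ is a subgradient sequence, and a subsequence converges in norm to some $b\in S_{X^*}$. Along this subsequence, both $\langle b,a_m-x\rangle$ and $\|a_m-x\|$ tend to $d(x)$. By uniform convexity, the corresponding $a_m$ converge to a nearest point.

The same argument applies to every subsequence of $(a_m)$. Since the nearest point is unique, $(a_m)$ converges.

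For general $X$, a countable iteration produces a countable $\mathbb Q$-linear subspace $Y_0$ with two properties:

- its closure $Y$ contains $\sigma(\mathbb D)$;
- for $y\in Y_0$ and rational $s>d(y)$, the set $Y_0\cap A\cap B(y,s)$ is nonempty and has the same diameter as $A\cap B(y,s)$.

Approximating centres and radii shows that, for all $y\in Y$,
$$\operatorname{dist}(y,A\cap Y)=d(y),\qquad \operatorname{diam}(A\cap B(y,s))\le\operatorname{diam}(A\cap Y\cap B(y,s'))\quad(d(y)<s<s').$$
So $A\cap Y$ is a set of uniqueness in $Y$, and its analogue of $W$ is contained in $W$. Apply the separable case in $Y$. ∎

Lemma 4.2 has the following consequence.

$(*)$ *If $V\subset X$ is nonempty, open and convex, then $W\cap V\ne\emptyset$, and every continuous map $\partial\mathbb D\to W\cap V$ extends to a continuous map $\mathbb D\to W\cap V$.*

Indeed, extend the map into $V$ by convexity, and then perturb it.

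*Proof of (1).* We may assume $\eta\le d$. Cover $X\setminus A$ by open balls $V_i\subset X\setminus A$ such that $V_i\subset B(x,\eta(x)/2)$ for all $x\in V_i$. Take a locally finite partition of unity $(\psi_i)$ on $X\setminus A$ subordinate to this cover.

For a finite set $I$ of indices, let $\Delta_I$ be the simplex with vertex set $I$, and put $V_I=\operatorname{conv}\bigcup_{i\in I}V_i$. By $(*)$ and induction on $|I|$, there are compatible continuous maps $h:\Delta_I\to W\cap V_I$. Define
$$q(x)=h\bigl((\psi_i(x))_i\bigr)\in W\qquad(x\notin A).$$
By local finiteness, $q$ is continuous. For $I=\{i:\psi_i(x)>0\}$, we have $q(x)\in V_I\subset B(x,\eta(x)/2)$.

Set $R=P\circ q$ off $A$, and let $R$ be the identity on $A$. For $x\notin A$,
$$\|Rx-x\|\le d(q(x))+\|q(x)-x\|\le d(x)+\eta(x)\le2d(x).$$
The last bound gives continuity at the points of $A$. A retract of a Banach space is an absolute retract.

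*Proof of (2).* Let $\sigma:\partial\mathbb D\to A\cap B(x,r)$ be continuous, with $k\ge1$, and put $r_0=\max\|\sigma-x\|<r$. Extend $\sigma$ by
$$\sigma(\lambda s)=x+\lambda(\sigma(s)-x)\qquad(s\in\partial\mathbb D,\ 0\le\lambda\le1).$$
Every point $y$ of the image satisfies $\|y-x\|+d(y)\le r_0$. A sufficiently close perturbation $\tilde\sigma$ from Lemma 4.2 therefore maps $\mathbb D$ into
$$\{y\in W:\|y-x\|+d(y)<r\}.$$
Then $P\circ\tilde\sigma$ extends the original map within $A\cap B(x,r)$.

So this set, if nonempty, is path connected with trivial homotopy groups. It is an open subset of an absolute retract, hence an absolute neighbourhood retract. Such a space is contractible [Hu]. ∎

## 5. Proof of Theorem E

We use the following characterization of Hilbert space.

**Toruńczyk's theorem** [To]. *A separable completely metrizable absolute retract $Y$ is homeomorphic to $\ell_2$ if and only if it has the following property. For every open cover $\mathcal U$ of $Y$ and every sequence of continuous maps $f_n:Q\to Y$ from the Hilbert cube $Q$, there are continuous maps $g_n:Q\to Y$ such that $g_n$ is $\mathcal U$-close to $f_n$ and the family $(g_n(Q))_n$ is discrete in $Y$.*

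Let $A$ be a set of uniqueness in a separable Hilbert space $H$. By Theorem D, for each $\beta>0$ there is a continuous map $R:H\to A$ with
$$\|Rx-x\|^2\le\operatorname{dist}(x,A)^2+\beta . \tag{5.1}$$

**Lemma 5.1.** *Let $a,c\in A$ and $t\in[0,1]$. Put*
$$u=(1-t)a+tc,\qquad \omega=(1-t)\|a\|^2+t\|c\|^2 .$$
*There is a sequence $(b_n)$ in $A$ that converges weakly to $u$ and satisfies $\limsup\|b_n\|^2\le\omega$.*

*Proof.* Compare $Rx$ with $a$ and with $c$ in (5.1), and average. This gives
$$\|Rx\|^2\le\omega+\beta+2\langle x,Rx-u\rangle . \tag{5.2}$$
Let $\pi$ be the orthogonal projection onto a finite-dimensional subspace $F$ containing $u$. On $F$, consider the continuous vector field $V(x)=\pi Rx-u+\beta x$. By (5.2),
$$\langle x,V(x)\rangle\ge\beta\|x\|^2-(\omega+\beta)/2,$$
which is positive for large $\|x\|$. By Brouwer's theorem, $V$ has a zero $x$. At this zero, (5.2) becomes $\|Rx\|^2+2\beta\|x\|^2\le\omega+\beta$. Hence
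$$\|Rx\|^2\le\omega+\beta,\qquad\|\pi Rx-u\|^2=\beta^2\|x\|^2\le\beta(\omega+\beta)/2 .$$
Let $\beta\to0$ while $F$ increases through subspaces with dense union. ∎

**Lemma 5.2.** *Let $\pi$ be an orthogonal projection of finite rank, and let $M>0$. Then $A$ is also a set of uniqueness for the equivalent Hilbert norm given by $|x|^2=\|x\|^2+M\|\pi x\|^2$.*

*Proof.* The $|\cdot|$-nearest points to a given point are the minimizers on $A$ of a function of the form
$$J(c)=\|c\|^2+M\|\pi c\|^2-2\langle x,c\rangle .$$
Let $a$ be a minimizer and let $c\in A$. Evaluating $J$ along the sequence from Lemma 5.1 gives
$$J(a)\le(1-t)J(a)+tJ(c)-Mt(1-t)\|\pi(c-a)\|^2 .$$
Subtract $J(a)$, divide by $t$, and let $t\downarrow0$. We obtain
$$J(c)-J(a)\ge M\|\pi(c-a)\|^2. \tag{5.3}$$
On expansion, this reads $\|c\|^2-\|a\|^2-2\langle x-M\pi a,c-a\rangle\ge0$. So $a$ is a nearest point to $x-M\pi a$ in the original norm.

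If $a'$ is another minimizer, (5.3) gives $\pi a'=\pi a$. Thus $a$ and $a'$ are nearest to the same point in the original norm, and $a=a'$. ∎

The next lemma is a substitute for convex combinations within $A$. Its bounds do not depend on the dimension of the parameter set.

**Lemma 5.3.** *Let $a:Q\to A$ and $t:Q\to[0,1]$ be continuous. Let $c\in A$, $z\in H$ and $\eta>0$, and put $u=(1-t)a+tc$. There is a continuous map $g:Q\to A$ such that, pointwise on $Q$,*
$$\|g-a\|^2\le t\|c-a\|^2+\eta,\qquad|\langle z,g-u\rangle|\le\eta .$$

*Proof.* Put $\beta=\eta/3$ and $\omega=(1-t)\|a\|^2+t\|c\|^2$. For $\pi$ and $M$ as in Lemma 5.2, consider
$$b\mapsto\|b\|^2+M\|\pi(b-u)\|^2 .$$
This differs from $\bigl|b-\frac M{1+M}\pi u\bigr|^2$ by a quantity independent of $b$. By Lemma 5.1, its infimum on $A$ is at most $\omega$. By Lemma 5.2, we may apply (5.1) in the norm $|\cdot|$. We obtain a continuous map $g:Q\to A$ with
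$$\|g\|^2+M\|\pi(g-u)\|^2\le\omega+\beta .$$

In particular, $\|g\|$ is bounded independently of $\pi$ and $M$. Choose $\pi$ sufficiently close to the identity on the compact set $a(Q)\cup\{z\}$, and choose $M$ sufficiently large. Then $|\langle y,g-u\rangle|\le\beta$ for every $y$ in that set. This gives the second inequality, and also
$$\|g-a\|^2\le\omega-2\langle u,a\rangle+\|a\|^2+3\beta=t\|c-a\|^2+\eta. \qquad∎$$

*Proof of Theorem E.* If $A$ is boundedly compact, the sequences in Lemma 5.1 converge in norm. So $A$ is convex.

Suppose $A$ is not boundedly compact. Then there are $\delta>0$ and points $c_m\in A$, converging weakly to some $c\in H$, with $\|c_m-c\|\ge2\delta$. The unit vectors $z_m=(c_m-c)/\|c_m-c\|$ tend weakly to zero. After discarding finitely many terms, $\langle z_m,c_m\rangle\ge\delta$.

By Theorem D, $A$ is a separable complete absolute retract. We verify Toruńczyk's condition. Let $\mathcal U$ and $(f_n)$ be given, and put
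$$\varepsilon(a)=\tfrac12\min\Bigl\{1,\ \sup_{U\in\mathcal U}\operatorname{dist}(a,A\setminus U)\Bigr\},\qquad \theta(a)=\frac{\varepsilon(a)^2}{2+2\sup_m\|c_m-a\|^2}.$$
Both functions are continuous and positive on $A$. If $a,b\in A$ and $\|b-a\|\le\varepsilon(a)$, then $a$ and $b$ lie in a common member of $\mathcal U$.

Suppose $g_1,\dots,g_{n-1}$ have been chosen. Put $t=\theta\circ f_n$ and $t_0=\min_Qt>0$. Choose $m$ so large that $|\langle z_m,\cdot\rangle|\le\delta t_0/4$ on the compact set $f_n(Q)\cup\bigcup_{l<n}g_l(Q)$. Apply Lemma 5.3 with $a=f_n$, $c=c_m$, $z=z_m$ and
$$\eta=\min\Bigl\{\delta t_0/4,\ \tfrac12\min_Q(\varepsilon\circ f_n)^2\Bigr\}.$$
The resulting map $g_n$ satisfies $\|g_n-f_n\|\le\varepsilon\circ f_n$, so it is $\mathcal U$-close to $f_n$. Moreover, for $s\in Q$ and $y\in\bigcup_{l<n}g_l(Q)$,
$$\|g_n(s)-y\|\ge\langle z_m,g_n(s)-y\rangle\ge\delta t(s)-\tfrac34\delta t_0\ge\tfrac14\delta\,\theta(f_n(s)). \tag{5.4}$$
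So the compact sets $g_n(Q)$ are pairwise disjoint.

If this family were not discrete, there would be indices $n_1<n_2<\cdots$ and points $s_i$ with $g_{n_i}(s_i)\to p\in A$. The points $a_i=f_{n_i}(s_i)$ form a bounded sequence. By (5.4), $\theta(a_i)\to0$, and hence $\varepsilon(a_i)\to0$. It follows that $a_i\to p$ and $\varepsilon(p)=0$, a contradiction.

Thus $A$ is homeomorphic to $\ell_2$. Its closed convex hull is also a set of uniqueness that is not boundedly compact, so it too is homeomorphic to $\ell_2$. ∎

**Remaining questions.** These arguments do not decide whether Theorem C(1) holds in $L_p$ for $1<p<2$, or whether Theorem E extends to all separable uniformly convex and uniformly smooth spaces.
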